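\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bs}{\backslash}
\newcommand{\n}{\mathbf n}
\newcommand{\p}{\mathbf p}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Quantum Variance in Short Windows]{The Quantum Variance of the Modular Surface in Short Spectral Windows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The quantum variance asymptotic of Sarnak and Zhao for cuspidal observables on the phase space of the modular surface is proved with the remainder $O(T^{5/27+\epsilon})$. It therefore holds in every spectral window of length $T^{\theta}$ with $5/27<\theta\le1$, which passes the exponent $1/5$ previously reached for upper bounds. In mean square the remainder is $O(T^\epsilon)$, so the asymptotic holds in almost all windows of length $T^\theta$ for every $0<\theta\le 1$.
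\end{abstract}

\section{Introduction}

Put $G=PSL(2,\R)$ and $\Gamma=PSL(2,\Z)$. Let $\phi_j$ be the real, $L^2$-normalized Hecke--Maass cusp forms on $\Gamma\bs\mathbb H$, with Laplace eigenvalues $\frac14+t_j^2$ and Hecke eigenvalues $\lambda_j(n)$. Starting from $\phi_{j,0}=\phi_j$, the raising and lowering operators produce unit vectors $\phi_{j,k}$ on $\Gamma\bs G$ by
$$E_\pm\phi_{j,\pm k}=(2it_j+2k+1)\phi_{j,\pm(k+1)},\qquad k\ge0.$$
The Wigner distribution of $\phi_j$ is
$$\omega_j(\psi)=\sum_{k\in\Z}\int_{\Gamma\bs G}\psi\,\phi_j\,\phi_{j,k}\,dg,$$
where $dg$ is the Haar measure that projects to hyperbolic area.

The space $L^2_{\rm cusp}(\Gamma\bs G)$ is the orthogonal sum of irreducible Hecke-invariant representations $\pi$. By a \emph{cusp form} on $\Gamma\bs G$ we mean a finite sum of $SO(2)$-finite vectors from these $\pi$. For two cusp forms $\psi_1,\psi_2$ set
$$V_j=L(1,\sym^2\phi_j)\,\omega_j(\psi_1)\overline{\omega_j(\psi_2)},\qquad S(T)=\sum_{t_j\le T}V_j.$$
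Following work of Luo and Sarnak \cite{LS1,LS2} and of Zhao \cite{Zh}, Sarnak and Zhao \cite{SZ} proved that
\begin{equation}\label{SZ}
S(T)=Q(\psi_1,\psi_2)T+o(T).
\end{equation}
They also diagonalized the quantum variance $Q$. Up to normalization, it is $L(\frac12,\pi)$ times the symmetrized variance of the geodesic flow on the component belonging to $\pi$.

Our subject is the remainder in \eqref{SZ}, which decides how short a window $T<t_j\le T+H$ can be while still exhibiting the variance $Q$. For observables on the surface and a smooth window of length $T^{1-\epsilon}$, Zhao \cite{Zh} has the remainder $O(T^{1/2+\epsilon})$. Nelson \cite{N} proves the analogue of \eqref{SZ} for compact arithmetic surfaces with an unspecified power saving. In much shorter windows the known results are upper bounds
\begin{equation}\label{upper}
\sum_{T<t_j\le T+H}|\omega_j(\psi)|^2\ll HT^\epsilon
\end{equation}
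for $\psi$ of mean zero on the surface. Jung \cite{Ju} reached $H=T^{1/3}$. Khan and Young \cite{KY} reached $H=T^{1/5}$ when $\psi$ is an Eisenstein series, and recently Wang, Wang and Zhu \cite{WWZ} obtained $H=T^{1/5}$ for smooth compactly supported observables. We pass this exponent, with an asymptotic formula and on the phase space.

\begin{theorem}\label{T1}
For cusp forms $\psi_1,\psi_2$ on $\Gamma\bs G$ and $\epsilon>0$,
$$S(T)=Q(\psi_1,\psi_2)T+O(T^{5/27+\epsilon}).$$
\end{theorem}

On average the exponent can be lowered to zero.

\begin{theorem}\label{T2}
For cusp forms $\psi_1,\psi_2$ on $\Gamma\bs G$ and $\epsilon>0$,
$$\frac1T\int_T^{2T}|S(t)-Q(\psi_1,\psi_2)t|^2\,dt\ll T^\epsilon.$$
\end{theorem}

\begin{remark}
The statement one would most like is $S(T)=QT+O(T^\epsilon)$ for every $T$. We obtain it only in mean square. The observables are fixed and cuspidal throughout, and implied constants may depend on them.
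\end{remark}

\begin{remark}
Proposition \ref{dual} expresses the remainder through the Rankin--Selberg coefficients of forms of half-integral weight. Estimating that expression trivially gives the exponent $1/5$, the counterpart of $3/5$ in the Rankin--Selberg problem. In integral weight $3/5$ was lowered by Huang \cite{Hu} and by Dasgupta, Leung and Young \cite{DLY}, using the factorization $\zeta(s)L(s,\sym^2f)$. No such factorization is available here.
\end{remark}

Chebyshev's inequality and the bound $L(1,\sym^2\phi_j)\gg t_j^{-\epsilon}$ of \cite{HL} give the following.

\begin{corollary}
Let $H=T^\theta$ with $0<\theta\le1$ fixed. Then
$$\frac1H\sum_{t<t_j\le t+H}L(1,\sym^2\phi_j)\,\omega_j(\psi_1)\overline{\omega_j(\psi_2)}=Q(\psi_1,\psi_2)+o(1)$$
for all $t\in[T,2T]$ outside a set of measure $O(T^{1+\epsilon}H^{-2})$. If $\theta>5/27$ there are no exceptions. The unweighted bound \eqref{upper} holds for every cusp form $\psi$ when $\theta\ge5/27$.
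\end{corollary}

The paper is arranged as follows. Section 2 converts a Hecke-twisted sum of the $\omega_j(\psi)$ into integrals over geodesics, by a trace formula of the kind studied by Bir\'o \cite{Bi}. Section 3 takes its mean square over the Hecke index. This is a classical version of Nelson's use of Parseval's identity for theta lifts \cite{N}. The outcome is a dual sum resembling the one found in \cite{KY}.

The dual sum has length $N$ and a phase of size $U$, and the critical range is $N\approx U^{3/2}$. The bound $N^{3/4+\epsilon}U^{2/5}$, proved for such sums in integral weight by Huang, Sun and Zhang \cite{HSZ}, is nontrivial only for $N>U^{8/5}$. In Section 5 we obtain $N^{11/14+\epsilon}U^{2/7}$, which is nontrivial for $N>U^{4/3}$. As in \cite{HSZ} we begin with the circle method and Voronoi summation. These lead to a family of unitary operators on $L^2(\R)$. We then pass from a vector $F$ to $F\otimes\bar F$, in the spirit of Bernstein and Reznikov \cite{BR}, but only after cutting $F$ into small pieces in phase space. This replaces the operators by area-preserving maps of the plane, acting at frequencies near $U^{1/2}$ instead of $U$. Section 4 proves a spectral gap for these maps by van der Corput differencing. The theorems are deduced in Section 6.

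We write $e(x)=e^{2\pi ix}$, and $A\lessapprox B$ for $A\ll_\epsilon T^\epsilon B$. A quantity is \emph{negligible} if it is $O(T^{-C})$ for every $C$. In Sections 4 and 5 these conventions refer to $U$ in place of $T$.

\section{Closed Geodesics}

Fix one of the representations $\pi$. For $n>0$, each class of integral binary quadratic forms of discriminant $n$ determines an oriented geodesic in $\Gamma\bs G$, closed unless $n$ is a square. Let $\mu_n(\psi)$ be the sum of the integrals of $\psi$ over these geodesics. This functional is invariant under the geodesic flow and time reversal. Such functionals on $\pi$ form a space of dimension at most one \cite[Proposition 3.1]{LRS}, so
\begin{equation}\label{mu}
\mu_n(\psi)=n^{1/4}c(n)\eta(\psi)\qquad(\psi\in\pi\text{ smooth})
\end{equation}
for a fixed continuous functional $\eta$. If $\pi$ comes from an odd Maass form or has weight $2\bmod 4$, then $\mu_n$ vanishes on $\pi$ and we take $c=0$. Otherwise, by the theorems of Shintani, Kohnen and Katok--Sarnak (\cite{Ko,KS}, see also \cite{LRS}), the $c(n)$ are the normalized Fourier coefficients of positive index of a Hecke cusp form in Kohnen's plus space for $\Gamma_0(4)$. This form is a Maass form of weight $\frac12$, or is holomorphic of weight $\equiv\frac12\bmod 2$. We write $c(n)$ for its coefficients of negative index as well. Thus $c(n)=0$ unless $n\equiv0,1\bmod4$.

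\begin{lemma}\label{mom}
We have $\sum_{|n|\le N}|c(n)|^2\ll N$ and $\sum_{0<n\le N}|c(n)|^4\ll N^{1+\epsilon}$.
\end{lemma}

\begin{proof}
The first bound is Hecke's, from Parseval's identity and the boundedness of the form. For fundamental discriminants $d>0$ one has $|c(d)|^2\ll L(\frac12,\pi\otimes\chi_d)$ by \cite{KZ,BM}. Shimura's relation and \cite{Kim} give $c(dr^2)\ll|c(d)|r^{7/64+\epsilon}$. The quadratic large sieve \cite{HB} and the approximate functional equation give $\sum_{d\le N}L(\frac12,\pi\otimes\chi_d)^2\ll N^{1+\epsilon}$. The second bound follows.
\end{proof}

Let $\mathbf e_0,\mathbf e_1$ be the standard basis of $\C^2$, indexed modulo $2$, and put
$$\mathbf c(n)=c(n)\mathbf e_n,\qquad x_n=\sqrt{|n|/2}.$$
Separating even and odd indices and replacing $z$ by $z/4$ turns a form in the plus space into a $\C^2$-valued cusp form for $SL(2,\Z)$, as in \cite[\S5]{EZ}. Its multiplier $\mathsf R(\gamma)$ is unitary, multiplicative up to sign, and independent of $\pi$. We have $\mathsf R\sm1101=\diag(1,i)$, and $\mathsf R\sm0{-1}10$ is a scalar multiple of $\sm111{-1}$. For an integer column vector $(k,b)$ define $Z(k,b)\mathbf e_n=i^{kb}(-1)^{kn}\mathbf e_{n+b}$. A check on the two generators gives
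\begin{equation}\label{pauli}
\mathsf R(\gamma)Z(\mathbf v)\mathsf R(\gamma)^{-1}=Z(\gamma\mathbf v).
\end{equation}

We use the Voronoi formula in the following form. If $\gamma=\sm a*q{a'}\in SL(2,\Z)$, $q>0$ and $F\in C_c^\infty(0,\infty)$, then
\begin{multline}\label{vor}
\sum_{n>0}\frac{\mathbf c(n)}{\sqrt{x_n}}e\Big(\frac{an}{4q}\Big)F(x_n)\\
=\frac{\mathsf R(\gamma)}{\sqrt q}\sum_{m\ne0}\frac{\mathbf c(m)}{\sqrt{x_m}}e\Big(-\frac{a'm}{4q}\Big)\int F(x)\mathcal J^{\sgn m}\Big(\frac{xx_m}q\Big)dx.
\end{multline}
This is the usual formula (see \cite{AC} and \cite[\S5.1]{BC}), obtained by Mellin inversion from the transformation law under $\gamma$. In vector notation all moduli $q$ appear on the same footing. The kernel $\mathcal J^+(y)$ is $\sqrt y$ times a fixed combination of $J$-Bessel functions of $2\pi y$, and $\mathcal J^-(y)$ is a multiple of $\sqrt y$ times a $K$-Bessel function of $2\pi y$. Hence for $y\gg1$, $i\ge0$ and certain constants $\beta_\pm^\infty$,
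\begin{equation}\label{bes}
\mathcal J^+(y)=\sum_\pm e(\pm y)\beta_\pm(y),\quad(\beta_\pm-\beta_\pm^\infty)^{(i)}\ll y^{-1-i},\quad(\mathcal J^-)^{(i)}\ll y^{-C}.
\end{equation}

Fix a nonzero $\chi\ge0$ in $C_c^\infty(1,2)$. For $T\le t\le2T$ consider the point-pair invariant
$$k_t(z,z')=t^{1/2}\chi(\delta)e^{it\delta},\qquad\delta=\dist(z,z').$$
Its Selberg transform is
$$h_t(t')=2\pi t^{1/2}\int\chi(\delta)e^{it\delta}P_{-1/2+it'}(\cosh\delta)\sinh\delta\,d\delta.$$
The asymptotic expansion of the Legendre function gives, for $t'\ge0$,
\begin{equation}\label{sel}
|h_t(t')|^2=\Phi(t-t')+O\big(t^{-1}(1+|t-t'|)^{-C}\big).
\end{equation}
Here $\Phi(v)$ is a positive multiple of $|\int\chi(\delta)(\sinh\delta)^{1/2}e^{iv\delta}d\delta|^2$. It is a nonnegative Schwartz function, positive on $[-1,1]$, and we scale $\chi$ so that $\int\Phi=1$.

Let $\psi\in\pi$ have a single weight. Then $\omega_j(\psi)=P(t_j)^{-1}\int\psi\,\phi_j\,E\phi_j\,dg$, where $E=E_\pm^k$ for a suitable sign and $k$, and $P(t)=\prod_{0\le m<k}(2it+2m+1)$. Define $\omega_{t'}(\psi)$ in the same way from the Eisenstein series at $\frac12+it'$, conjugating the undifferentiated factor. Its Hecke eigenvalues are $d_{it'}(\ell)=\sum_{ab=\ell}(a/b)^{it'}$. Put
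\begin{multline*}
\mathcal A(\ell)=\sum_jh_t(t_j)\frac{P(t_j)}{P(t)}\omega_j(\psi)\lambda_j(\ell)\\
+\frac1{2\pi}\int_0^\infty h_t(t')\frac{P(t')}{P(t)}\omega_{t'}(\psi)d_{it'}(\ell)\,dt'.
\end{multline*}

\begin{proposition}\label{trace}
For $\ell\le T^{O(1)}$ we have, with a negligible error,
$$\mathcal A(\ell)=\ell^{-1/4}\sum_{n>2\sqrt\ell}c(n^2-4\ell)e^{2itu}\sigma_t(u),\qquad n=2\sqrt\ell\cosh u.$$
The function $\sigma_t$ is supported in $[\frac12,1]$ and satisfies $(t\partial_t)^i\partial_u^j(\sigma_t-\sigma_\infty)\ll t^{-1}$ for a fixed smooth $\sigma_\infty$.
\end{proposition}

\begin{proof}
By the pretrace formula and $\int\psi=0$,
$$\mathcal A(\ell)=\frac1{P(t)\sqrt\ell}\int_{\Gamma\bs G}\psi(g)\sum_\gamma E_{g'}k_t(gi,\gamma g'i)\Big|_{g'=g}\,dg,$$
where $\gamma$ runs over integer matrices of determinant $\ell$ modulo $\pm1$. After division by $P(t)$ the summand is $t^{1/2}e^{it\delta}\chi_t(g^{-1}\gamma g)$, with $\delta=\dist(gi,\gamma gi)$. The amplitude $\chi_t$ is smooth on $G$, is supported where $1<\delta<2$, and depends smoothly on $1/t$ near $0$.

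If $\gamma$ has trace $n\ge0$, then on $\mathbb H$
$$|\nabla\delta|^2=4-\frac{n^2}{\ell\cosh^2(\delta/2)}.$$
For $n\le2\sqrt\ell\cosh\frac14$ this is bounded below on the support. At height $y\gg1$ only $(\ell y)^{O(1)}$ matrices contribute, and all derivatives of $\psi$ decay rapidly. Repeated integration by parts makes these terms negligible.

For larger $n$ the matrices correspond to the binary quadratic forms of discriminant $n^2-4\ell$. Let $\mathsf A$ be the diagonal subgroup and $\mathsf a=\diag(e^u,e^{-u})$. Unfolding shows that they contribute
$$\Big(\frac t\ell\Big)^{1/2}\int_{\mathsf A\bs G}\mu_{n^2-4\ell}(\pi(g)\psi)\,e^{it\dist(gi,\mathsf agi)}\chi_t(g^{-1}\mathsf ag)\,dg.$$
This vanishes for $u\ge1$. Insert \eqref{mu}. If $y$ is the signed distance from $gi$ to the axis of $\mathsf a$, the phase satisfies $\sinh(\delta/2)=\sinh u\cosh y$. Its only critical point is $y=0$, which is nondegenerate and has $\delta=2u$. Stationary phase in $y$ completes the proof.
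\end{proof}

\section{The Dual Sum}

Let $\psi_i\in\pi_i$, $i=1,2$, each have a single weight. We attach the index $i$ to the objects of Section 2, and define
$$\mathfrak c(d)=\sum_{\substack{mr^2=d\\ m,r\ge1}}(-1)^{rm}c_1(m)\overline{c_2(m)},\qquad\widetilde S(T)=\sum_jV_j\int_{-\infty}^T\Phi(t-t_j)\,dt.$$
Define $v_0=v_0(t,d)>0$ and $\vartheta=\vartheta(t,d)$ by
\begin{equation}\label{phase}
\sinh^2v_0=\frac{\pi\sqrt d}{4t},\qquad\vartheta=4t(v_0+\sinh v_0\cosh v_0).
\end{equation}
Then $\partial_t\vartheta=4v_0$.

\begin{proposition}\label{dual}
There is a constant $Q^*$ such that $\widetilde S(T)=Q^*T+\mathcal E(T)+O(T^\epsilon)$, where
$$\mathcal E(t)=t^{-1/4}\sum_\pm\sum_{d\ge1}\frac{\mathfrak c(d)}{d^{5/8}}e^{\pm i\vartheta(t,d)}A_\pm(t,d).$$
The functions $A_\pm$ vanish unless $d\ll t^2$, and $(t\partial_t)^i(d\partial_d)^jA_\pm\ll1$.
\end{proposition}

\begin{proof}
Fix $w\in C_c^\infty(1,2)$ with $\int w=\zeta(2)$. For $T\le t\le2T$ and $T^{100}\le L\le T^{200}$ we compute
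$$\Sigma=\frac1L\sum_\ell w(\ell/L)\mathcal A_1(\ell)\overline{\mathcal A_2(\ell)}$$
in two ways.

\emph{The spectral side.} Spectral parameters outside $[T/2,3T]$ contribute negligibly. For the others, apply Mellin inversion to the sum over $\ell$ and move the Rankin--Selberg series to $\Re s=\frac34$. By the convexity bound the new integrals contribute $O(T^{10}L^{-1/4})$ in total. The poles of the cuspidal diagonal give
$$M(t)=\sum_j|h_t(t_j)|^2\frac{P_1(t_j)\overline{P_2(t_j)}}{P_1(t)\overline{P_2(t)}}V_j.$$
The only other poles come from pairs of Eisenstein series, whose Dirichlet series is $\prod_{\pm,\pm}\zeta(s\pm it'\pm it'')/\zeta(2s)$. Integrating at distance $1/\log L$ from the set of poles shows that the residues have sum $\lessapprox(1+|t'-t''|)^{-2}$. The unfolding in \cite{LS1,Ja} gives
$$\omega_{t'}(\psi_i)\lessapprox T^{-1/2}|L(\tfrac12+2it',\pi_i)|,$$
and $\int_0^{3T}|L(\frac12+2it',\pi_i)|^2dt'\lessapprox T$. Therefore
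\begin{equation}\label{spec}
\int_T^{2T}|\Sigma-M(t)|\,dt\lessapprox1.
\end{equation}

\emph{The geometric side.} Proposition \ref{trace} turns $\Sigma$ into a sum over $\ell,n_1,n_2$. Put $D_i=n_i^2-4\ell$ and $b=n_1-n_2$. By Lemma \ref{mom} the terms with $b=0$ give $Q(L)+O(1/T)$, where $Q(L)$ is formed with the functions $\sigma_{i,\infty}$ and does not depend on $t$ or $T$.

Let $b\ne0$, and write $u_1=u+v$, $u_2=u-v$, $x=x_{D_1}$, $x'=x_{D_2}$. Then
\begin{equation}\label{coord}
\sqrt\ell=\frac b{4\sinh u\sinh v},\qquad x,x'=\frac b{2\sqrt2}(\coth v\pm\coth u).
\end{equation}
We regard
$$F_b=(\ell/L)^{-1/2}w(\ell/L)e^{4itv}\sigma_{1,t}(u+v)\overline{\sigma_{2,t}(u-v)}$$
as a function of $(x,x')$. On its support $x,x'\asymp\sqrt L$, $bv>0$ and $|v|\asymp|b|/\sqrt L$. The support has area $O(|b|\sqrt L)$, and the derivatives of order $i$ are $O((T/|b|)^i)$.

A pair $D_1,D_2\equiv0,1\bmod4$ arises from integers $\ell,n_1,n_2$ exactly when $D_1-D_2\equiv b^2+2bD_2\pmod{4b}$. The product of $c_1(D_1)\overline{c_2(D_2)}$ with the indicator of this congruence is
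$$\frac1{|b|}\sum_{k\bmod b}e\Big(\frac{k(D_1-D_2)}{4b}\Big)\langle\mathbf c_1(D_1),Z(k,b)\mathbf c_2(D_2)\rangle.$$
Write $(k,b)=r(a,q)$ with $(a,q)=1$, $q>0$ and $r\ne0$. By \eqref{pauli}, $Z(k,b)=\mathsf R(\gamma)Z(r,0)\mathsf R(\gamma)^{-1}$ for $\gamma$ as in \eqref{vor}. Apply \eqref{vor} in both variables. The multipliers cancel, and the sum over $a$ is a Ramanujan sum $\mathcal R_q$. So the terms with $b\ne0$ give
\begin{equation}\label{after}
L^{-3/2}\sum_{r\ne0}\sum_{q\ge1}\frac1{|r|q^2}\sum_{m\equiv m'\,(4)}\frac{(-1)^{rm}c_1(m)\overline{c_2(m')}}{\sqrt{x_mx_{m'}}}\mathcal R_q\Big(\frac{m-m'}4\Big)I,
\end{equation}
where
$$I=\iint\sqrt{xx'}F_{rq}(x,x')\mathcal J_1^{\sgn m}\Big(\frac{xx_m}q\Big)\overline{\mathcal J_2^{\sgn m'}\Big(\frac{x'x_{m'}}q\Big)}dx\,dx'.$$
Integration by parts and \eqref{bes} give
$$I\ll|r|qL\,(1+|r|x_m/T)^{-C}(1+|r|x_{m'}/T)^{-C}.$$
Hence we may assume $|r|x_m,|r|x_{m'}\le T^2$, and each pair $(r,q)$ contributes $O(L^{-1/2}(T/|r|)^3)$.

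Insert a factor $\chi_0(T^5v)$, where $\chi_0$ is smooth, vanishes near $0$ and equals $1$ outside $[-1,1]$. The part removed obeys the same bounds and has $q\ll T^{-5}\sqrt L$, so it is $O(T^{-2})$. For $m\ne m'$ the Ramanujan sum is at most $|m-m'|$, so these terms give $O(T^5L^{-1/2}\log L)$.

For $m=m'$ change variables by \eqref{coord}, so that
$$dx\,dx'=\frac{r^2q^2\,du\,dv}{4(\sinh u\sinh v)^2}.$$
The arguments of the kernels become $Y_\pm=\frac14r\sqrt{|m|}(\coth v\pm\coth u)$, which are free of $q$. With $q_0=4r^{-1}\sqrt L\sinh u\sinh v$, the sum over $q$ reduces to
$$\sum_q\varphi(q)w(q^2/q_0^2)=\tfrac12q_0^2+O(q_0\log L).$$
Thus \eqref{after} equals, up to $O(1/T)$,
\begin{multline*}
\sum_{r,m\ne0}\frac{(-1)^{rm}c_1(m)\overline{c_2(m)}}{|r|\sqrt{|m|}}\\
\times\iint_{rv>0}e^{4itv}\chi_0(T^5v)G_t(u,v)\mathcal J_1^{\sgn m}(Y_+)\overline{\mathcal J_2^{\sgn m}(Y_-)}\,du\,dv,
\end{multline*}
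where $G_t$ is a constant multiple of $(\sinh u_1\sinh u_2)^{1/2}\sigma_{1,t}(u_1)\overline{\sigma_{2,t}(u_2)}$.

Put $d=|m|r^2$. For $m<0$, one integration by parts in $v$ bounds the integral by $O(T^{-1}d^{-C})$. For $m>0$, \eqref{bes} produces the exponentials $e^{\pm i\pi\sqrt d\coth u}$ and $e^{\pm i\pi\sqrt d\coth|v|}$. The amplitudes and their $u$-derivatives have bounded variation in $v$. For the first pair we integrate by parts repeatedly in $u$ and once in $v$, and again get $O(T^{-1}d^{-C})$.

For the second pair the phase is $4tv\pm\pi\sqrt d\coth|v|$. It is stationary only at $v=\pm v_0$, with value $\pm\vartheta$. On a dyadic range $|v|\asymp V$ away from this point, each integration by parts saves $tV+\sqrt d/V\gg T^{1/2}$. Near this point, stationary phase \cite{KPY} gives $(v_0/t)^{1/2}e^{\pm i\vartheta}$ times a function with the properties stated for $A_\pm$. Since $v_0\asymp d^{1/4}t^{-1/2}$, we have shown that
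\begin{equation}\label{geom}
\Sigma=Q(L)+t^{-3/4}\sum_\pm\sum_d\frac{\mathfrak c(d)}{d^{3/8}}e^{\pm i\vartheta}A^0_\pm(t,d)+O(1/T),
\end{equation}
with such functions $A^0_\pm$, which are independent of $L$ and $T$.

\emph{Comparison.} Integrate \eqref{geom} over $[T,T']$, where $T'\le2T$. Integrate each oscillating term by parts repeatedly, using $\partial_t\vartheta=4v_0$. Each step saves $tv_0\gg T^{1/2}$, and the boundary terms define $\mathcal E$. With \eqref{spec} we get
\begin{equation}\label{int}
\int_T^{T'}M(t)\,dt=Q(L)(T'-T)+\mathcal E(T')-\mathcal E(T)+O(T^\epsilon).
\end{equation}
It follows that $Q(L)$ varies by $O(T^{-1+\epsilon})$ on $[T^{100},T^{200}]$. Letting $T$ run through powers of two, we see that $Q(L)$ has a limit $Q^*$, which may replace it in \eqref{int}.

Trivially $\mathcal E(t)\ll t^{1/2}$. For $\psi_1=\psi_2$ the $V_j$ are nonnegative, so \eqref{int} and \eqref{sel} give $\sum_{t_j\le T}|V_j|\ll T$. By Cauchy's inequality this holds in general. Hence, by \eqref{sel}, replacing $M(t)$ with $\sum_j\Phi(t-t_j)V_j$ changes \eqref{int} by $O(1)$. Summing over dyadic intervals proves the proposition.
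\end{proof}

\section{A Spectral Gap}

Let $U$ be large and $U^{1/6}\le K\le U^{3/11}$. Put
$$\rho=U^{1/2},\qquad R=(K^3/\rho)^{1/7},\qquad h=R^2,\qquad\tau=\rho R.$$
These parameters satisfy
\begin{equation}\label{par}
\tau h^3=K^3,\qquad1\le h^3\le K,\qquad K^2\le\tau,\qquad R^5\le\rho.
\end{equation}
Let $f$ be a real function in a fixed bounded subset of $C_c^\infty(\R)$, such that
\begin{equation}\label{f}
\|f(s)-2\sqrt s\,\|_{C^3[1/2,3]}\ll U^{-1/3}.
\end{equation}
For $l\in\R^2$ write $l^\perp=(-l_2,l_1)$ and define
$$\kappa_l(z)=z+f'(l\cdot z)l^\perp\qquad(z\in\R^2).$$
This map preserves area and $l\cdot z$. Its inverse is obtained by changing the sign of $f$.

Fix a constant $C_0$ and a point $l_0$, and let
$$\Omega=\{z:|z|\le C_0,\ \tfrac34\le l_0\cdot z\le\tfrac52\}.$$
Let $\mathcal B$ be a disc of sufficiently small fixed radius about $l_0$. Let $\mathcal L$ be a translate of $\Z^2$, and let $\varpi\ge0$ be a smooth function on $\R^2$ of integral one, supported in a small disc about the origin. Define
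$$\mathcal T_lW=h^{-2}\sum_{k\in\mathcal L}\varpi\Big(\frac{k-Kl}h\Big)W\circ\kappa_{k/K}.$$

\begin{proposition}\label{gap}
Let $\|W\|_2\lessapprox1$. Suppose that $W$ has negligible $L^2$-mass outside $\Omega$, that $\widehat W$ has negligible $L^2$-mass outside $|\xi|\lessapprox\tau$, and that for each fixed $C$
\begin{equation}\label{low}
\|\widehat W\|_{L^2(|\xi|\le C\tau/h)}\lessapprox h^{-1/2}.
\end{equation}
Suppose the same of $W'$. Then $\int_{\mathcal B}|\langle W,\mathcal T_lW'\rangle|\,dl\lessapprox h^{-1}$.
\end{proposition}

The proof rests on a counting lemma. For $\n\in\R^2$ let $Y_\n(z,l)=d\kappa_l(z)^{-1}(\n\cdot\nabla_l)\kappa_l(z)$. With the derivatives of $f$ evaluated at $l\cdot z$,
\begin{equation}\label{Y}
Y_\n=f'\,\n^\perp+f''\,(\n\cdot z)\,l^\perp-f'f''\,(l\cdot\n^\perp)\,l^\perp.
\end{equation}
Fix a small $c_0>0$. Call $\p=(z,\xi)$ \emph{good} if $z$ is within $O(\tau^{-1/2})$ of $\Omega$ and
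$$\tau/h\le|\xi|\lessapprox\tau,\qquad|\xi\cdot z|\ge c_0|\xi|.$$
Let $\mathcal N(\p,l)$ be the number of $\n\in\Z^2$ with $|\n|\ll h$ and
\begin{equation}\label{res}
\dist\big(K^{-2}\nabla_l(\xi\cdot Y_\n(z,l)),\Z^2\big)\lessapprox h^{-1}.
\end{equation}

\begin{lemma}\label{count}
If $\p$ is good, then $\int_{\mathcal B}\mathcal N(\p,l)\,dl\lessapprox1$. The same holds with $-f$ in place of $f$.
\end{lemma}

\begin{proof}
Replacing $\pm f$ by $\pm2\sqrt s$ changes the vector in \eqref{res} by $\lessapprox\tau hK^{-2}U^{-1/3}\le h^{-1}$, so we may do so. Use the coordinates
$$s=l\cdot z,\quad v=\pm\frac{\xi\cdot l^\perp}{\xi\cdot z},\qquad n_1=\n\cdot z,\quad n_2=\pm\frac{\xi\cdot\n^\perp}{\xi\cdot z}.$$
These linear changes have bounded coefficients and determinant $\pm1$. By \eqref{Y}, $K^{-2}\xi\cdot Y_\n=\pm\lambda\Psi$, where $\lambda=|\xi\cdot z|/2K^2\gg1/h$ and
$$\Psi=n_2(2s^{-1/2}+vs^{-1})-n_1(vs^{-3/2}+v^2s^{-2}).$$
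Put $y=s^{-1/2}\asymp1$ and $p=v/s\ll1$. Then
\begin{gather*}
\Psi_s=y^2\big(n_1(\tfrac32py+2p^2)-n_2(y+p)\big),\qquad\Psi_v=y^2\big(n_2-n_1(y+2p)\big),\\
\Psi_{ss}=y^4\big(n_2(\tfrac32y+2p)-n_1(\tfrac{15}4py+6p^2)\big),\\
\Psi_{sv}=y^4\big(n_1(\tfrac32y+4p)-n_2\big),\qquad\Psi_{vv}=-2y^4n_1.
\end{gather*}
So the linear map $B_l:\n\mapsto\nabla_l\Psi$ has norm $\asymp1$ and determinant of size $\asymp|2y+3p|$. The Hessian of $\Psi$ has norm $\asymp|\n|$ and determinant $-y^8\Delta_l(\n)$, where
$$\Delta_l(\n)=(n_2-2pn_1)^2+\tfrac94y(y+2p)n_1^2.$$

Let $\lambda_0=\min(\lambda,1)$. Fix $\n$, and consider a disc about $l$ whose radius is a small multiple of $\lambda_0/(\lambda h)$. On this disc $\lambda\nabla\Psi$ varies by $O(\lambda_0)$ and is affine up to $O(1/h)$. The proportion of the disc on which \eqref{res} holds is therefore zero unless
\begin{equation}\label{near}
\dist(\lambda B_l\n,\Z^2)\lessapprox\lambda_0.
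\end{equation}
The singular values of the Hessian are $\asymp|\n|$ and $\asymp|\Delta_l(\n)|/|\n|$, so in any case the proportion is
$$\lessapprox\big(1+\lambda_0|\n|+\lambda_0^2|\Delta_l(\n)|\big)^{-1}.$$
It suffices to sum this over the $\n$ satisfying \eqref{near}, and then to integrate over the doubled disc $2\mathcal B$.

Divide the range of $\n$ into squares of side $1/\lambda_0$. On each square the last expression varies by a bounded factor, and $\lambda B_l\n$ stays in a set of bounded diameter if $\lambda<1$. In that case \eqref{near} confines $B_l\n$ to $\lessapprox1$ discs of radius $\lessapprox1$. So each square contains $\lessapprox(|2y+3p|+1/h)^{-1}$ admissible $\n$. If $\lambda\ge1$ this count is trivial. Also
$$\int_{|\mathbf m|\ll h}\frac{d\mathbf m}{1+|\Delta_l(\mathbf m)|}\ll|y+2p|^{-1/2}\log^2(2h).$$
Altogether
$$\int_{\mathcal B}\mathcal N(\p,l)\,dl\lessapprox\iint_{y,p\ll1}\frac{dy\,dp}{(|2y+3p|+1/h)\,|y+2p|^{1/2}}\lessapprox1,$$
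because the linear forms $2y+3p$ and $y+2p$ are independent.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gap}]
Fix $g\in C_c^\infty(\R^2)$ with $\|g\|_2=1$, and form the wave packets
$$g_\p(x)=\tau^{1/2}g(\tau^{1/2}(x-z))e(\xi\cdot x),\qquad\p=(z,\xi).$$
The map $W\mapsto a(\p)=\langle W,g_\p\rangle$ is an isometry into $L^2(\R^4)$, and $W=\int a(\p)g_\p\,d\p$. We may discard the packets with $z$ not within $O(\tau^{-1/2})$ of $\Omega$, and those outside $|\xi|\lessapprox\tau$. Let $\kappa$ be an area-preserving diffeomorphism with bounded derivatives. For the remaining packets, integration by parts shows that $\langle g_\p,g_{\p'}\circ\kappa\rangle$ is negligible unless
\begin{equation}\label{match}
|z'-\kappa(z)|\lessapprox\tau^{-1/2},\qquad|\xi-d\kappa(z)^{t}\xi'|\lessapprox\tau^{1/2}.
\end{equation}
In particular its absolute value has integral $\lessapprox1$ in either variable.

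Write $W=W_1+W_2$, where $W_1$ collects the good packets, and likewise $W'=W_1'+W_2'$. If $z'=\kappa_l(z)$ and $\xi=d\kappa_l(z)^t\xi'$, then with $s=l\cdot z$,
$$\xi'\cdot z'-\xi\cdot z=(f'(s)-sf''(s))\,\xi\cdot l^\perp.$$
Here $f'-sf''\gg1$, and the bounded vectors $z,l^\perp$ have determinant $s\asymp1$. Hence $|\xi\cdot z|+|\xi'\cdot z'|\gg|\xi|\asymp|\xi'|$. If $c_0$ is small, it follows that two packets which satisfy \eqref{match} and are not good have $|\xi|,|\xi'|\ll\tau/h$. By \eqref{low} we get $\langle W_2,\mathcal T_lW_2'\rangle\lessapprox h^{-1}$.

By Cauchy's inequality it now suffices to prove
\begin{equation}\label{TT}
\int_{\mathcal B}\|\mathcal T_l^*W_1\|_2^2\,dl\lessapprox h^{-2}
\end{equation}
and the same bound for $\mathcal T_lW_1'$. The second follows from the proof of the first on changing the sign of $f$. Opening the square gives
$$\|\mathcal T_l^*W_1\|_2^2=h^{-2}\sum_{|\n|\ll h}\iint_{\rm good}a(\p)\overline{a(\p')}\mathcal K_\n(\p,\p')\,d\p\,d\p',$$
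where
$$\mathcal K_\n=h^{-2}\sum_{k\in\mathcal L}\varpi\Big(\frac{k-Kl}h\Big)\varpi\Big(\frac{k+\n-Kl}h\Big)\int g_\p(x)\overline{g_{\p'}(x+X_k(x))}\,dx$$
and $x+X_k(x)=\kappa_{(k+\n)/K}^{-1}\kappa_{k/K}(x)$. By Taylor's formula,
$$X_k(x)=-K^{-1}Y_\n(x,k/K)+O(h^2/K^2),$$
and this may be differentiated in $x$ and $k/K$. By \eqref{match}, $|\mathcal K_\n|$ has integral $\lessapprox1$ in either variable, and we may assume
\begin{equation}\label{close}
|z'-z|\lessapprox h/K,\qquad|\xi'-\xi|\lessapprox\tau h/K.
\end{equation}

Fix $x$ and consider the sum over $k$. The derivatives of $X_k$ of order $i$ in $k$ are $O(hK^{-1-i})$. By \eqref{par}, those of the amplitude are $O(h^{-i})$, and for $i\ge2$ those of the phase $-\xi'\cdot X_k$ are $\lessapprox h^{-i}$. The gradient of the phase is
$$K^{-2}\nabla_l(\xi\cdot Y_\n(z,l))+O(U^\epsilon\tau h^2/K^3),$$
and $\tau h^2/K^3=1/h$. Poisson summation therefore shows that $\mathcal K_\n$ is negligible unless $\p$ satisfies \eqref{res}. In that case $\p'$ does too, by \eqref{close}. Schur's test gives
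$$\|\mathcal T_l^*W_1\|_2^2\lessapprox h^{-2}\int_{\rm good}|a(\p)|^2\mathcal N(\p,l)\,d\p$$
up to a negligible error, and Lemma \ref{count} yields \eqref{TT}.
\end{proof}

\section{Exponential Sums}

The aim of this section is the following estimate.

\begin{proposition}\label{sum}
Let $f$ be as in Section 4, let $w$ lie in a bounded subset of $C^\infty(\R)$ and be supported in $[1,2]$, and let $r\in\Z$. For $0<N\le U^{17/11}$,
$$\mathcal S=\sum_{n>0}(-1)^{rn}c_1(n)\overline{c_2(n)}\,w\big(\sqrt{n/N}\big)e\big(Uf(\sqrt{n/N})\big)\lessapprox N^{11/14}U^{2/7}.$$
\end{proposition}

We use the standard Weyl calculus on $L^2(\R)$, see \cite{Fo}. Let $D=\frac1{2\pi i}\partial_x$ and $\hat z=(x,D)$. The operator $\Op(b)$ has kernel $\int b(\frac{x+x'}2,y)e((x-x')y)dy$. For $g\in SL(2,\R)$ the metaplectic operator $\mathcal M(g)$, defined up to a unimodular scalar, satisfies $\mathcal M(g)^{-1}\Op(b)\mathcal M(g)=\Op(b\circ g)$. The Wigner function
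$$W_F(x,y)=\int F(x+\tfrac s2)\overline{F(x-\tfrac s2)}e(-sy)\,ds$$
satisfies $\int W_FW_{F'}=|\langle F,F'\rangle|^2$ and $|\widehat W_F|\le\|F\|_2^2$.

With the parameters of Section 4, consider the unitary operators
$$u_k=e\big(Uf(k\cdot\hat z/K\rho)\big),\qquad k\in\R^2.$$

\begin{lemma}\label{sieve}
Let $\mathcal L$ be a translate of $\Z^2$. For $k\in\mathcal L$ with $|k|\ll K$, let $b_k$ lie in a fixed bounded subset of $C_c^\infty(\R^2)$ and be supported where $1\le k\cdot z/K\le2$. Then for all $F,F'\in L^2(\R)$,
$$K^{-2}\sum_k\big|\langle u_k\Op(b_k(\cdot/\rho))F,F'\rangle\big|^2\lessapprox R^{-2}\|F\|_2^2\|F'\|_2^2.$$
\end{lemma}

\begin{proof}
We may assume $\|F\|_2=\|F'\|_2=1$. By a finite covering we may also assume that $k/K$ lies in the concentric half $\frac12\mathcal B$ of a disc as in Section 4, with $C_0$ large.

Choose $\theta\ge0$ in $C_c^\infty(\R)$ with $\sum_{n\in\Z}\theta(\cdot-n)=1$. For $\zeta\in R\Z^2$ put
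$$F_\zeta=\theta\Big(\frac{x-\zeta_1}R\Big)\theta\Big(\frac{D-\zeta_2}R\Big)F,\qquad a_\zeta=\|F_\zeta\|_2+U^{-1},$$
and define $F'_\zeta,a'_\zeta$ likewise. Then $F=\sum F_\zeta$. Only $|\zeta|\ll\rho$ contribute non-negligibly, and over this range $\sum a_\zeta^2\ll1$. For every multi-index $\alpha$ we have $\|(\hat z-\zeta)^\alpha F_\zeta\|_2\ll R^{|\alpha|}$. By interpolation,
\begin{equation}\label{loc}
\|(\hat z-\zeta)^\alpha F_\zeta\|_2\lessapprox R^{|\alpha|}a_\zeta.
\end{equation}
Thus, up to negligible tails, $W_{F_\zeta}$ lives on $|z-\zeta|\lessapprox R$ and its Fourier transform lives on $|\xi|\lessapprox R$. Expanding the symbol at $\zeta$ gives
$$\Op(b_k(\cdot/\rho))F_\zeta=b_k(\zeta/\rho)F_\zeta+(R/\rho)\widetilde F_\zeta,$$
where $\widetilde F_\zeta$ also satisfies \eqref{loc}.

After a metaplectic rotation, $u_k$ is multiplication by $e(\varphi(x))$ with $\varphi^{(i)}\ll\rho^{2-i}$. So it preserves \eqref{loc}, with the centre moved by $\tilde\kappa(z)=\rho\kappa_{k/K}(z/\rho)$. Moreover $\varphi(x+\frac s2)-\varphi(x-\frac s2)=s\varphi'(x)+O(|s|^3/\rho)$, so Plancherel's theorem gives
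\begin{equation}\label{egorov}
\|W_{u_kF_\zeta}-W_{F_\zeta}\circ\tilde\kappa^{-1}\|_2\lessapprox R^3\rho^{-1}a_\zeta^2.
\end{equation}

Only pairs with $|\zeta'-\tilde\kappa(\zeta)|\lessapprox R$ interact, and each $\zeta$ or $\zeta'$ lies in $\lessapprox1$ such pairs. If $b_k(\zeta/\rho)\ne0$, both points of the pair lie in
$$\Omega_0=\rho\{z:|z|\le C_0-1,\ 0.9\le l_0\cdot z\le2.1\}.$$
Cauchy's inequality over the interacting pairs now gives
$$\big|\langle u_k\Op(b_k(\cdot/\rho))F,F'\rangle\big|^2\lessapprox\frac{R^2}{\rho^2}+\sum_{\zeta,\zeta'\in\Omega_0}\frac{|\langle u_kF_\zeta,F'_{\zeta'}\rangle|^2}{a_\zeta a'_{\zeta'}}.$$
Put $W(z)=\rho\sum_{\zeta\in\Omega_0}W_{F_\zeta}(\rho z)/a_\zeta$, and define $W'$ likewise. These do not depend on $k$. By \eqref{egorov}, the last sum equals
$$\langle W,W'\circ\kappa_{k/K}\rangle+O(U^\epsilon R^3/\rho).$$
The sum is nonnegative for every $k$, and $\int_{\mathcal B}h^{-2}\varpi((k-Kl)/h)dl=K^{-2}$ when $k/K\in\frac12\mathcal B$. So the quantity to be estimated is
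$$\lessapprox\int_{\mathcal B}|\langle W,\mathcal T_lW'\rangle|\,dl+R^3/\rho.$$

The terms of $W$ have overlap $\lessapprox1$, so $\|W\|_2\lessapprox1$. The two support conditions of Proposition \ref{gap} follow from \eqref{loc}. A smooth cutoff of $W_{F_\zeta}$ to frequencies $O(1/R)$ still lives on $|z-\zeta|\lessapprox R$, and has norm $O(a_\zeta^2/R)$ because $|\widehat W_{F_\zeta}|\le a_\zeta^2$. As $\rho/R=\tau/h$, this proves \eqref{low}. Proposition \ref{gap} and \eqref{par} finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sum}]
Put $X=\sqrt{N/2}$ and $K=X/\rho\le U^{3/11}$. If $K<U^{1/6}$ the trivial bound $O(N)$ suffices. Otherwise the claim is that $\mathcal S\lessapprox N/R$.

\emph{Dissection.} Let $\nu_i=\sum_{n>0}\mathbf c_i(n)x_n^{-1/2}\delta_{x_n}$, $u=e(Uf(x/X))$ and $Z=Z(r,0)$. Put $J=\lceil K^2\rceil$, and for $0\le j<J$ let
$$\alpha_j=j/J,\qquad b^j(x,y)=w(x/X)\,\theta\big(J(y/x-\alpha_j)\big).$$
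The product $\langle\mathbf c_1(n'),Z\mathbf c_2(n)\rangle$ vanishes unless $n\equiv n'\bmod4$. For such pairs, with $\bar x=(x_n+x_{n'})/2$, the kernel of $\sum_j\Op(b^j)$ at $(x_n,x_{n'})$ is
$$\bar x\,w(\bar x/X)\int_0^1e\big(\alpha(n-n')/4\big)d\alpha.$$
Hence
\begin{equation}\label{diss}
\mathcal S=\sum_j\mathcal S_j,\qquad\mathcal S_j=\langle u\Op(b^j)\nu_1,Z\nu_2\rangle.
\end{equation}

Let $g_j=\sm K0{K\alpha_j}{1/K}$. Then $b^j(\rho g_jz)$ is independent of $j$ and lies in a bounded subset of $C_c^\infty(\R^2)$. By reduction theory there are $\gamma_j=\sm a*q{a'}\in SL(2,\Z)$ with $q\ge0$, and a power of two $\Lambda=\Lambda_j\ge1$, such that
$$s_j=\diag(\Lambda,\Lambda^{-1})\gamma_j^tg_j$$
lies in a fixed compact set. Its first row shows that
\begin{equation}\label{dio}
1\le q\ll K/\Lambda,\qquad|a+q\alpha_j|\ll1/(K\Lambda).
\end{equation}
So the number of $j$ with a given $\Lambda$ is
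$$\ll\sum_{q\ll K/\Lambda}q\Big(1+\frac K{q\Lambda}\Big)\ll K^2/\Lambda^2.$$
The first row of $s_j^{-1}$ is $k_j/K$, where $k_j=(a'/\Lambda,-\Lambda q)$. For given $\Lambda$ the vectors $k_j$ lie in $\Lambda$ translates of $\Z^2$. Each occurs $O(1)$ times. Indeed, if $k_j=k_{j'}$ then the bounded matrix $s_j^{-1}s_{j'}$ has lower left entry in $K^2(\alpha_{j'}-\alpha_j+\Z)$.

\emph{Voronoi summation.} Put
$$\tilde\nu_i=\sum_{m>0}\sum_\pm\beta^\infty_{i,\pm}\mathbf c_i(m)x_m^{-1/2}\delta_{\pm x_m},\qquad\nu_{i,j}=\mathsf R(\gamma_j)\mathcal M(\gamma_j^t)^{-1}\tilde\nu_i.$$
Here $\mathcal M(\gamma_j^t)^{-1}$ is normalized to have kernel $q^{-1/2}e(-(ax^2-2xx'+a'x'^2)/2q)$. Let
$$\Pi_j=\chi_1\big(K(D-\alpha_jx)/\rho\big)w_1(x/X),$$
where $w_1\in C_c^\infty(0,\infty)$ equals $1$ near $[1,2]$ and $\chi_1\in C_c^\infty(\R)$ equals $1$ on a large interval. Conjugating by $\mathcal M(g_j)$ shows that $u\Op(b^j)$ and $\Pi_j^*u\Op(b^j)\Pi_j$ differ by a kernel with negligible Schwartz seminorms. We claim that
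\begin{equation}\label{inv}
\|\Pi_j(\nu_i-\nu_{i,j})\|_2\lessapprox1.
\end{equation}

By duality it is enough to test $\nu_i-\nu_{i,j}$ on $e(-\alpha_jx^2/2)F(x)$, where $F$ is supported on $x\asymp X$ and $\|F^{(n)}\|_2\ll(\rho/K)^n$. Apply \eqref{vor} to $e(-(\alpha_j+a/q)x^2/2)F(x)$. By \eqref{dio} its $n$-th derivative has norm $O((\rho/q)^n)$, so only $x_m\lessapprox\rho$ matter. The terms with $m<0$ are negligible because $X/q\gg\rho$. Replacing $\beta_\pm$ by $\beta_\pm^\infty$ gives exactly $\nu_{i,j}$. By \eqref{bes} and Lemma \ref{mom} the error in doing so is
$$\ll\sum_{x_m\lessapprox\rho}\frac{|c_i(m)|}{\sqrt{qx_m}}\,X^{1/2}\frac q{Xx_m}\lessapprox\Big(\frac{q\rho}X\Big)^{1/2}\ll1.$$
This proves \eqref{inv}.

\emph{Summing over the arcs.} Let $\chi_2\in C_c^\infty(\R)$ equal $1$ on a sufficiently large interval, and put
$$F_{i,\Lambda}=\chi_2(D/\rho)\chi_2(x/\rho)\mathcal M(\diag(\Lambda,\Lambda^{-1}))\tilde\nu_i.$$
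This involves the points $\pm x_m$ with $x_m\ll\rho/\Lambda$, which are $\gg1/\rho$ apart, and frequencies $O(\Lambda\rho)$ before the dilation. The mean value theorem for exponential sums gives
$$\|F_{i,\Lambda}\|_2^2\ll\Lambda\rho\sum_{x_m\ll\rho/\Lambda}\frac{|c_i(m)|^2}{x_m}\ll\rho^2.$$
Up to a unimodular scalar, $\mathcal M(s_jg_j^{-1})$ carries $\nu_{i,j}$ to $\mathsf R(\gamma_j)\mathcal M(\diag(\Lambda,\Lambda^{-1}))\tilde\nu_i$. It conjugates $u\Op(b^j)$ into $u_{k_j}\Op(b_{k_j}(\cdot/\rho))$, with a symbol as in Lemma \ref{sieve}. This operator and the conjugate of $\Pi_j$ live on $|z|\ll\rho$, so the cutoffs $\chi_2$ can be inserted with a negligible error. In particular $\|\Pi_j\nu_{i,j}\|_2\ll\rho$, and \eqref{inv} gives
$$\mathcal S_j=\big\langle u_{k_j}\Op(b_{k_j}(\cdot/\rho))\mathsf R(\gamma_j)F_{1,\Lambda},Z\mathsf R(\gamma_j)F_{2,\Lambda}\big\rangle+O(U^\epsilon\rho).$$

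Bound this inner product by the four inner products of scalar components. Apply Cauchy's inequality in $j$, and then Lemma \ref{sieve} to each of the $\Lambda$ translates of $\Z^2$. From \eqref{diss} we obtain
$$\mathcal S\lessapprox K^2\rho+\sum_\Lambda\frac K\Lambda\Big(\frac{\Lambda K^2}{R^2}\Big)^{1/2}\rho^2\ll\frac{K^2\rho^2}R\ll\frac NR.\qedhere$$
\end{proof}

\section{Removing the Smoothing}

By polarization it suffices to prove the theorems when $\psi_1=\psi_2$. By sesquilinearity Proposition \ref{dual} applies, with $\mathcal E$ a finite sum of expressions of the stated kind. Now $V_j\ge0$, so $\widetilde S$ is nondecreasing. Since $\Phi$ decays rapidly and is positive on $[-1,1]$, we have for $t\asymp T$
\begin{equation}\label{sharp}
|S(t)-\widetilde S(t)|\ll1+\sum_{|n|\le T^\epsilon}\big(\widetilde S(t+n+1)-\widetilde S(t+n-1)\big).
\end{equation}
Split $\mathcal E$ smoothly into $O(\log T)$ sums $\mathcal E_N$, each with one sign and with $N\le d\le4N$, $N\ll T^2$. Put $U=(t/\pi)^{1/2}N^{1/4}$, so that $v_0\asymp U/T$.

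\begin{proof}[Proof of Theorem \ref{T1}]
Let $H=T^{5/27+2\epsilon}$, and let $g\ge0$ in $C_c^\infty(0,1)$ have integral one. By monotonicity $\widetilde S(T)$ lies between the two averages $\int\widetilde S(T\pm Hs)g(s)ds$. Since $\partial_t\vartheta=4v_0$, the corresponding averages of $\mathcal E_N$ are negligible unless $U\le T^{22/27-\epsilon}$. In that range, for large $T$,
$$N\le U^{17/11},\qquad N\le T^{34/27},\qquad v_0^2\ll U^{-5/11}.$$
By \eqref{phase}, $\vartheta=2\pi Uf(\sqrt{d/N})$, where $f(s)=2\sqrt s+O(v_0^2)$ together with all derivatives on a neighbourhood of $[\frac12,3]$. After a cutoff $f$ satisfies \eqref{f}. Write $d=mr^2$ and apply Proposition \ref{sum} with length $N/r^2$. The sum over $r$ converges, and
$$\mathcal E_N(t)\lessapprox T^{-1/4}N^{-5/8}N^{11/14}U^{2/7}\ll T^{-3/28}N^{13/56}\le T^{5/27}.$$
Hence $\widetilde S(T)=Q^*T+O(H)$. By \eqref{sharp}, $S(T)=Q^*T+O(T^{5/27+3\epsilon})$, and comparison with \eqref{SZ} shows that $Q^*=Q(\psi_1,\psi_2)$.
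\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Proposition \ref{dual} and \eqref{sharp}, it is enough to show that $\int_{T/2}^{3T}|\mathcal E_N(t)|^2dt\lessapprox T$. For $d,d'\asymp N$, the first $t$-derivative of $\vartheta(t,d)-\vartheta(t,d')$ has size $\asymp U|d-d'|/(NT)$, and each further derivative gains a factor $T^{-1}$. Insert a smooth majorant, open the square and integrate by parts. This bounds the integral by a constant times
$$T^{1/2}N^{-5/4}\sum_{d,d'\asymp N}|\mathfrak c(d)\mathfrak c(d')|\Big(1+\frac{U|d-d'|}N\Big)^{-2}.$$
The fourth moment in Lemma \ref{mom} gives $\sum_{d\asymp N}|\mathfrak c(d)|^2\lessapprox N$. Since $U\asymp T^{1/2}N^{1/4}$, the last expression is
$$\lessapprox T^{1/2}N^{-1/4}(1+N/U)\ll T^{1/2}+N^{1/2}\ll T.\qedhere$$
\end{proof}

\end{document}
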